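\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rep}{\mathsf{rep}}

\begin{document}

\title[Deterministically approximating volumes of polytopes]
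{Deterministically approximating the volumes of Kostka polytopes and of general polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Narayanan and Srivastava gave a deterministic polynomial-time algorithm that
estimates the volume of the Kostka polytope $\GT(\la,\mu)$ within a factor
$\exp(O(n\log n))$, provided that $\la$ and $\mu$ are integer $n$-tuples with
polynomially bounded entries. We reduce the factor to $\exp(O(n))$, and we allow
$\la$ and $\mu$ to be arbitrary rational vectors written in binary. The estimate
is a saddle-point formula whose error does not depend on the size or the
conditioning of the input.

We also show that approximation factors sub-exponential in the dimension do not
require the special structure of Kostka polytopes. The volume of any polytope in
$\R^d$ given by $m$ inequalities can be deterministically approximated within a
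factor $e^{\eps d}$, in polynomial time when $\eps$ is fixed and $m=O(d)$, and in
quasi-polynomial time for every $m$, even with $\eps=1/\mathrm{polylog}(d)$. This
applies in particular to the Horn density function. The proof uses a convex
program over low-degree controls of a Gaussian random walk.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Volume computation is a standard example of a problem for which randomness
appears to help. Exact computation is \#P-hard for a polytope given by linear
inequalities~\cite{DF88}, while the randomized algorithm of Dyer, Frieze and
Kannan~\cite{DFK91} reaches any prescribed relative error in polynomial time. A
deterministic polynomial-time algorithm that sees a body in $\R^d$ only through
an oracle can achieve the factor $\exp(O(d\log d))$~\cite{GLS}, and cannot do
essentially better~\cite{BF87}.

The oracle lower bound says nothing about algorithms that read the inequalities.
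Even so, deterministic factors of the form $\exp(o(d))$ have been obtained only
for particular families of polytopes. Usually one shows that the volume is close
to the value of some optimization problem, and then that this problem can be
solved efficiently. Narayanan and Srivastava~\cite{NS} did this for Kostka
polytopes, and asked whether a sub-exponential factor is also possible for the
hive polytopes of Knutson and Tao.

\subsection{Our contribution}

Let $\la_1>\dots>\la_n$ and $\mu\in\R^n$. The \emph{Kostka polytope}
$\GT(\la,\mu)$ consists of the real Gelfand-Tsetlin patterns with top row $\la$
and weight $\mu$ (Definition~\ref{def:kostka}). Its $\binom{n-1}2$-dimensional
volume $V_{\la,\mu}$ is an explicit multiple of the density at $\mu$ of the
diagonal of a uniformly random Hermitian matrix with spectrum $\la$. Put
\begin{equation}\label{eq:g}
S_\la(x)=\frac{\det[\exp(x_i\la_j)]_{1\le i,j\le n}}{\prod_{i<j}(x_i-x_j)},
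\qquad
g(y)=\log S_\la(y_1,\dots,y_{n-1},0)-\sum_{i<n}y_i\mu_i ,
\end{equation}
where $S_\la$ is extended to all of $\R^n$ by continuity. The main theorem
of~\cite{NS} compares $V_{\la,\mu}$ with $\exp(\min g)$. For an integral
partition $\la$ and an integral $\mu$ in the relative interior of its
permutohedron, the resulting bounds are within a factor
\[
\exp\bigl(n(\tfrac{11}{2}\log n+2\log\la_1+O(1))\bigr)
\]
of each other. They are computed in polynomial time when $\la_1\le\poly(n)$.

\medskip\noindent\textbf{Main result.}
Let $\mu$ be any point in the relative interior of the permutohedron of $\la$.
Then $g$ has a unique minimizer $y^*$, and we define
\begin{equation}\label{eq:estimate}
\cE(\la,\mu)=\sqrt{(n-1)!}\;\frac{\exp(g(y^*))}{\sqrt{\det\nabla^2g(y^*)}}.
\end{equation}
Theorem~\ref{thm:main} states that, for an absolute constant $C_0$,
\begin{equation}\label{eq:main}
(2\pi e)^{-(n-1)/2}\;\le\;\frac{V_{\la,\mu}}{\cE(\la,\mu)}\;\le\;C_0^{\,n-1}.
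\end{equation}
It also states that, for rational $\la$ and $\mu$, the estimate can be computed
to $k$ bits of relative accuracy in time polynomial in $k$ and the binary length
of the input.

\begin{remark}
In the setting of~\cite{NS}, the approximation factor thus falls from
$\exp(O(n\log n))$ to $\exp(O(n))$. The same guarantee holds when the entries of
$\la$ are exponentially large or exponentially close together, and when $\mu$ is
exponentially close to the boundary of the permutohedron.
\end{remark}

\begin{remark}
The constant $C_0$ comes from the slicing theorem of Klartag and
Lehec~\cite{KL25}. A sharp form of that theorem has been announced
in~\cite{OAI26}. It would give $C_0=1$, so that the ratio of the two bounds
in~\eqref{eq:main} would be less than $4.14^{\,n-1}$. Our theorems do not rely
on this announcement.
\end{remark}

\noindent\textbf{General polytopes.}
Our second result removes the restriction to Kostka polytopes, at the price of a
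weaker factor. Let $K\subset\R^d$ be any polytope given by $m$ rational
inequalities. Theorem~\ref{thm:general} gives a deterministic algorithm that
approximates $\vol(K)$ within a factor $e^{\eps d}$, in time polynomial in the
input length and in
\[
(m/\eps)^{\,\eps^{-6}\log^{10}(m/(\eps d))}.
\]
This is polynomial time when $\eps$ is fixed and $m=O(d)$. For arbitrary $m$ and
any constant $a$, it gives the factor $\exp(d/\log^ad)$ in quasi-polynomial time.

\begin{remark}
Hive polytopes have $m=O(d)$. For every fixed $\eps>0$, the Horn density can
therefore be approximated within $\exp(\eps n^2)$ in polynomial time. The factor
$\exp(o(n^2))$ asked for in~\cite[Section~1.4]{NS} is reached in quasi-polynomial
time. See Corollary~\ref{cor:horn}.
\end{remark}

\subsection{Related work}

The closest earlier work is~\cite{NS}, from which we take the idea of tilting
the function $\nu\mapsto V_{\la,\nu}$ until its mean is $\mu$. As noted there,
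the Lorentzian property of normalized Schur polynomials~\cite{HMMS22} and the
capacity bounds of~\cite{BLP23} give comparable estimates for Kostka numbers.
Leake and Zhang~\cite{LZ26} have since made this algorithmic. They approximate
Kostka numbers within $(e(1+|\la|/n))^n$, in time polynomial in $n$ and
$|\la|=\sum_i\la_i$. Both the factor and the running time still grow with the
magnitude of $\la$. Maximum entropy programs on orbits of Hermitian matrices were
studied by Leake and Vishnoi~\cite{LV20}.

Up to a power of $2\pi$, \eqref{eq:estimate} is the classical saddle-point
approximation to a density. Barvinok and Hartigan~\cite{BH10} used that
approximation for sections of an orthant, under conditions that give a local
central limit theorem. The link between the Hessian of a logarithmic Laplace
transform and isotropic constants is due to Klartag~\cite{Kla06}. With the
slicing theorem available, the proof of~\eqref{eq:main} is short, and its depth
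lies in~\cite{KL25}.

For general polytopes, Barvinok and Rudelson~\cite{BR} obtain the factor
$\exp(O(m-d))$ in polynomial time. Dadush and Vempala~\cite{DV13} obtain
$(1+\eps)^d$ for symmetric bodies given by oracles, in time exponential in $d$.
Approximation schemes are known for certain truncated polytopes and
perturbations of cross-polytopes; see, e.g., \cite{GN25,Gun26,Bar26}. We know of
no earlier deterministic algorithm that reaches $(1+\eps)^d$ for every fixed
$\eps>0$ in time $2^{o(d)}$, even when $m=2d$. In the discrete setting,
guarantees of this kind were recently proved for the permanent~\cite{DJ26,KLM26}.

Our algorithm for general polytopes uses two known tools. One is the
representation of relative entropy as a control cost~\cite{Fol85,BD98,Leh13}. The
other is Kane's pseudorandom generator for Gaussian polynomial threshold
functions~\cite{Kan11}. Our analysis of the generator follows the hybrid argument
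and the local concentration idea of~\cite{OSTK,KM22}. The seed lengths in those
papers are polynomial in the inverse of the error. We need a polylogarithmic
dependence, which is possible because our test functions are smooth.

\subsection{Technical overview and organization}

Section~\ref{sec:prelim} contains the definitions and the results that we quote.
The remaining sections are arranged as follows.

\medskip\noindent\textbf{Bounds for Kostka polytopes.}
Up to normalization, $V_{\la,\mu}e^{-g(y^*)}$ is the value at its mean of a
log-concave density on $\R^{n-1}$. In~\cite{NS} this value is bounded using a
small ball around $\mu$ on one side, and the whole permutohedron on the other.
In Section~\ref{sec:kostka} we use the covariance of the density, which is
$\nabla^2g(y^*)$, on both sides.

\medskip\noindent\textbf{Lower bound on the volume of a polytope.}
If a Gaussian random walk can be steered into $K$ at small quadratic cost, then
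its endpoint has large entropy, so $K$ has large volume.
Section~\ref{sec:lower} shows that this remains true when each inequality is
violated by a small amount on average.

\medskip\noindent\textbf{Upper bound on the volume of a polytope.}
Section~\ref{sec:upper} shows that polynomial controls of low degree are nearly
optimal. We apply the Gaussian noise operator $U_\rho$ to an optimal control and
rescale about its mean by $1/\rho$. This does not increase the cost. By
convexity, the new endpoint lies in a copy of $K$ dilated by $1/\rho$. The new
control has exponentially decaying Hermite coefficients, so it can be truncated.

\medskip\noindent\textbf{Computing the estimates.}
Section~\ref{sec:main} gives the two algorithms. For Kostka polytopes, the
difficulty is that $\exp(x_i\la_j)$ can have exponentially many digits. We
rescale the rows and columns so that all entries lie in $[0,1]$ and the
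determinant is at least $2^{-\poly}$. For general polytopes, we express the
constraints on the control through a norm, and replace the Gaussian expectation
in that norm by an explicit finite sum.

\subsection{Discussion}

We do not obtain a factor $\exp(o(n))$ for Kostka polytopes, and our results
concern volumes and not Kostka numbers. For general polytopes, the exponent in
the running time grows with $1/\eps$ and with $\log(m/d)$. It thus remains open
whether a single polynomial-time algorithm achieves $\exp(o(d))$ for all
polytopes.

\section{Definitions and Preliminaries}\label{sec:prelim}

Logarithms are natural, $\|\cdot\|$ is the Euclidean norm of a vector, and
$t_+=\max\{t,0\}$. We write $\rep(\cdot)$ for the binary length of a list of
rational numbers, $h$ for differential entropy, and $H$ for Shannon entropy.

\subsection{Kostka and Schur-Horn polytopes}

Let $n\ge3$ and $N=\binom n2$. For $\nu\in\R^n$, write
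$\nu'=(\nu_1,\dots,\nu_{n-1})$.

\begin{definition}[\textbf{Kostka polytope}]\label{def:kostka}
For non-increasing $\la\in\R^n$, the polytope $\GT(\la)\subset\R^N$ consists of
the arrays $(z_{i,j})_{1\le j\le i\le n-1}$ with
$z_{i+1,j}\ge z_{i,j}\ge z_{i+1,j+1}$, where $z_{n,j}=\la_j$. The \emph{weight}
$\alpha(z)\in\R^n$ is given by $\alpha(z)_i=\sum_jz_{i,j}-\sum_jz_{i-1,j}$. We put
$\GT(\la,\mu)=\{z\in\GT(\la):\alpha(z)=\mu\}$, and denote its
$\binom{n-1}2$-dimensional volume by $V_{\la,\mu}$.
\end{definition}

The image of $\alpha$ is the permutohedron, or \emph{Schur-Horn polytope},
$\SH(\la)$. It consists of the $\nu$ that have the same sum as $\la$ and satisfy
\begin{equation}\label{eq:major}
\sum_{i\in I}\nu_i\le\la_1+\dots+\la_{|I|}
\qquad(\emptyset\ne I\subsetneq\{1,\dots,n\}).
\end{equation}
For $\mu\in\SH(\la)$, let $\omega$ be the least slack of $\mu$ in these
inequalities. We call $(\la,\mu)$ \emph{non-degenerate} if $\la$ has distinct
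entries, $\mu\in\SH(\la)$, and $\omega>0$. This can be tested by sorting $\mu$,
and $V_{\la,\mu}=0$ in all other cases~\cite[Section~4]{NS}.

\begin{proposition}[\textbf{\cite[Sections 2 and 3]{NS}}]\label{prop:NS}
Let $\la$ have distinct entries. The function $\nu\mapsto V_{\la,\nu}$ is
log-concave on $\SH(\la)$, and for all $x\in\R^n$,
\[
S_\la(x)=\int_{\GT(\la)}e^{x\cdot\alpha(z)}\,dz
=\frac1{\sqrt{(n-1)!}}\int_{\SH(\la)}V_{\la,\nu}\,e^{x\cdot\nu}\,d\nu'.
\]
\end{proposition}

\subsection{Log-concave densities}

\begin{theorem}[\textbf{Slicing theorem \cite[Section 1]{KL25}}]\label{thm:slicing}
There is an absolute constant $L_*$ with the following property. Let $f$ be a
log-concave probability density on $\R^k$ with mean $a$ and covariance $\Sigma$,
and put $L_f=e^{-h(f)/k}(\det\Sigma)^{1/(2k)}$. Then
\[
(2\pi e)^{-1/2}\le L_f\le L_*
\qquad\text{and}\qquad
L_f^k\le f(a)\sqrt{\det\Sigma}\le(eL_f)^k.
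\]
\end{theorem}

We also need three classical facts.
\begin{enumerate}
\item[(F1)] There is an absolute constant $c>0$ such that
$\E e^{cY/\sigma}\le2$ for every real log-concave $Y$ with mean $0$ and variance
$\sigma^2$. This follows from Borell's lemma.
\item[(F2)] If $Y\ge0$ has a log-concave density and mean $1$, then
$\E\varphi(Y)\le\int_0^\infty\varphi(t)e^{-t}dt$ for every convex $\varphi$. This
holds because the two densities have the same mass and mean, and the set where
the first exceeds the second is an interval.
\item[(F3)] The distance from the barycenter of a convex body in $\R^d$ to a
supporting hyperplane is at least $1/(d+1)$ times the width of the body in the
normal direction.
\end{enumerate}

\subsection{Gaussian space}

Norms of functions are taken with respect to the standard Gaussian measure. For
$f\in L^2$, let $f^{(j)}$ be the degree-$j$ part of its Hermite expansion. For
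$0\le\rho\le1$ and a standard Gaussian vector $y$, the noise operator is
\[
U_\rho f(x)=\E_yf\bigl(\rho x+\sqrt{1-\rho^2}\,y\bigr)=\sum_j\rho^jf^{(j)}(x).
\]
Nelson's hypercontractive inequality (see~\cite[Chapter~11]{OD14}) gives
\begin{align}
\|f\|_p^2&\le\sum_j(p-1)^j\|f^{(j)}\|_2^2&&(p\ge2),\label{eq:hyper1}\\
\|f^{(j)}\|_2&\le(p-1)^{-j/2}\|f\|_p&&(1<p\le2).\label{eq:hyper2}
\end{align}

\begin{theorem}[\textbf{F\"ollmer \cite{Fol85}; see \cite{Leh13}}]\label{thm:follmer}
Let $\pi$ be a probability measure on $\R^d$ whose relative entropy with respect
to the standard Gaussian measure is $\kappa<\infty$. On some filtered probability
space there are a standard Brownian motion $(B_s)$ and an adapted process $(v_s)$
such that $B_1+\int_0^1v_s\,ds$ has law $\pi$ and
$\frac12\E\int_0^1\|v_s\|^2ds=\kappa$.
\end{theorem}

\subsection{Polytopes and controlled walks}\label{sec:setup}

The following setting is used in Sections~\ref{sec:lower}, \ref{sec:upper}
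and~\ref{sec:comp-general}. Let $1/\eps\ge10$ be an integer. Let
\[
K=\{z\in\R^d:\ell_i(z)\ge0\text{ for }1\le i\le m\},
\]
where the $\ell_i$ are rational affine functions with $\|\nabla\ell_i\|\ge1$. We
assume that
\begin{equation}\label{eq:round}
\{\|z\|\le r\}\subseteq K\subseteq\{\|z\|\le\eps\},\qquad r=\frac{\eps}{4d^2}.
\end{equation}
In particular $m>d$. Set
\begin{equation}\label{eq:params}
\begin{gathered}
\Lambda=\Bigl\lceil\log\frac m{\eps d}\Bigr\rceil,\qquad
\delta=2^{-10\Lambda},\qquad A=14\Lambda,\qquad D=\frac{2A}\eps,\qquad
q=\frac{A^2}\eps,\\
\tau=1-\frac\eps{2q},\qquad T=\Bigl(\frac d{r\delta}\Bigr)^2,\qquad M=d(T+1).
\end{gathered}
\end{equation}
Then $D$ and $\sqrt T$ are integers, $q$ is an even integer, and
\begin{equation}\label{eq:param-facts}
\Lambda\ge3,\qquad \frac1\eps\le e^\Lambda,\qquad e^{-A/2}\le\delta,\qquad
\frac\eps{2q}\le1-\tau^2\le\frac\eps q.
\end{equation}

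\begin{definition}[\textbf{Controls}]
Let $\xi=(\xi_0,\dots,\xi_T)$ be a standard Gaussian vector in
$(\R^d)^{T+1}=\R^M$. A \emph{control} is a tuple $u=(u_0,\dots,u_T)$ of
square-integrable $\R^d$-valued functions of $\xi$, where $u_t$ depends only on
$\xi_0,\dots,\xi_{t-1}$. Its \emph{endpoint} and \emph{cost} are
\[
X_u=\frac1{\sqrt T}\sum_{t=0}^T(\xi_t+u_t),\qquad
J(u)=\frac12\sum_{t=0}^T\E\|u_t\|^2.
\]
The control has \emph{low degree} if all its coordinates are polynomials of
degree at most $D$. For a control $u$ and a point $z\in\R^d$, we write
\begin{equation}\label{eq:Pb}
P_i=\ell_i(X_u)-A\,\ell_i(z),\qquad b_i=(A+2\eps)\,\ell_i(z).
\end{equation}
\end{definition}

Both $P_i$ and $b_i$ are affine in $(u,z)$. The inequality $|P_i|\le b_i$ implies
$\ell_i(X_u)\ge-2\eps\,\ell_i(z)$. We measure its failure by the following
quantity.

\begin{definition}[\textbf{Smoothed norm}]
For $b\in\R$ and $G\in L^2$, put $G_x(y)=G(\tau x+\sqrt{1-\tau^2}\,y)$ and
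\[
\cN(b,G)=\E_x\bigl(b^q+\|G_x\|_q^q\bigr)^{1/q}
=\E_x\bigl(U_\tau(b^q+G^q)(x)\bigr)^{1/q}\in[0,\infty],
\]
where $x$ is a standard Gaussian vector in $\R^M$.
\end{definition}

For each $x$, the expression under the expectation is homogeneous and subadditive
in $(b,G)$, by Minkowski's inequality. Hence so is $\cN$.

\begin{lemma}\label{lem:norm}
For $b\ge0$ and $G\in L^2$,
\begin{align}
\E(|G|-b)_+&\le\cN(b,G)-b,\label{eq:norm1}\\
\cN(0,G)^2&\le\sum_j(1+\eps)^j\|G^{(j)}\|_2^2.\label{eq:norm2}
\end{align}
\end{lemma}

\begin{proof}
Jensen's inequality gives $\E_y\max\{b,|G_x(y)|\}\le(b^q+\|G_x\|_q^q)^{1/q}$.
Averaging over $x$ proves~\eqref{eq:norm1}.

If $y$ and $\tilde y$ are standard Gaussian vectors with correlation $a\in[0,1]$,
then $\tau x+\sqrt{1-\tau^2}\,y$ and $\tau x+\sqrt{1-\tau^2}\,\tilde y$ have
correlation $\tau^2+a(1-\tau^2)$. Computing $\E[G_x(y)G_x(\tilde y)]$ in two
ways, we get
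\[
\sum_ja^j\,\E_x\|G_x^{(j)}\|_2^2=\sum_j\bigl(\tau^2+a(1-\tau^2)\bigr)^j\|G^{(j)}\|_2^2 .
\]
Both sides are power series in $a$ with non-negative coefficients, so they agree
for all $a\ge0$. Take $a=q-1$. By~\eqref{eq:hyper1}, the left side is at least
$\E_x\|G_x\|_q^2\ge\cN(0,G)^2$. By~\eqref{eq:param-facts},
$\tau^2+a(1-\tau^2)\le1+\eps$.
\end{proof}

\section{Bounding the volume of a Kostka polytope: The Hessian of
\texorpdfstring{$\log S_\la$}{log S}}\label{sec:kostka}

Fix a non-degenerate pair $(\la,\mu)$, and let $g$ be as in~\eqref{eq:g}. By
Proposition~\ref{prop:NS}, for each $y\in\R^{n-1}$ the function
\begin{equation}\label{eq:fy}
f_y(\nu')=\frac{V_{\la,\nu}}{\sqrt{(n-1)!}}\exp\bigl(y\cdot(\nu'-\mu')-g(y)\bigr)
\end{equation}
is a log-concave probability density on $\R^{n-1}$. Differentiating under the
integral shows that its mean is $\mu'+\nabla g(y)$ and its covariance is
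$\nabla^2g(y)$. In particular $g$ is strictly convex. We first locate its
minimizer.

\begin{lemma}\label{lem:radial}
For every $y$ we have $y\cdot\nabla g(y)\ge\omega\|y\|_\infty-N$. Consequently
$g$ has a unique minimizer $y^*$, and $\|y^*\|_\infty\le N/\omega$.
\end{lemma}

\begin{proof}
Let $z_0$ maximize $y\cdot\alpha(z)'$ over $\GT(\la)$, and put
$\phi(z)=y\cdot(\alpha(z_0)'-\alpha(z)')$. Since $\phi$ is linear in $z-z_0$,
\[
t^N\int_{\GT(\la)}e^{-t\phi(z)}\,dz=\int_{z_0+t(\GT(\la)-z_0)}e^{-\phi(z)}\,dz .
\]
The domain on the right grows with $t$. So the logarithmic derivative of the left
side at $t=1$ is non-negative, which says that
\[
y\cdot\alpha(z_0)'-y\cdot(\mu'+\nabla g(y))\le N.
\]
By~\eqref{eq:major}, the points $\mu\pm\omega(e_i-e_n)$ belong to $\SH(\la)$.
Hence $y\cdot\alpha(z_0)'\ge y\cdot\mu'+\omega\|y\|_\infty$, and the first claim
follows. It shows that $g$ increases strictly along rays from the origin outside
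the cube $\|y\|_\infty\le N/\omega$, which gives the second.
\end{proof}

\begin{proposition}\label{prop:formula}
The bounds~\eqref{eq:main} hold with $C_0=eL_*$.
\end{proposition}

\begin{proof}
The density $f_{y^*}$ has mean $\mu'$ and covariance $\Sigma=\nabla^2g(y^*)$.
By~\eqref{eq:estimate} and~\eqref{eq:fy},
$f_{y^*}(\mu')\sqrt{\det\Sigma}=V_{\la,\mu}/\cE(\la,\mu)$. Now apply
Theorem~\ref{thm:slicing} with $k=n-1$.
\end{proof}

To compute $\det\Sigma$, we need to know that $\Sigma$ is not too close to being
singular and that the Hessian varies slowly.

\begin{lemma}\label{lem:hessian}
Suppose that $\la$ and $\mu$ are integral and $\la_n=0$. Then
$\Sigma\succeq c_1n^{-5}I$ for an absolute constant $c_1>0$, and for every $y$,
\begin{equation}\label{eq:stable}
e^{-\la_1\|y-y^*\|_1}\,\Sigma\preceq\nabla^2g(y)\preceq e^{\la_1\|y-y^*\|_1}\,\Sigma.
\end{equation}
All third partial derivatives of $g$ are at most $\la_1^3$ in absolute value.
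\end{lemma}

\begin{proof}
Here $\omega\ge1$. Convexity and Lemma~\ref{lem:radial} give, for all $y$,
\[
g(y)\ge g(y/2)+(y/2)\cdot\nabla g(y/2)\ge g(y^*)+\tfrac12\|y\|_\infty-N.
\]
Let $\theta$ be a unit vector, let $\sigma^2=\theta^\top\Sigma\theta$, and let
$t=c/\sigma$ with $c$ as in (F1). The marginal of $f_{y^*}$ in direction $\theta$
is log-concave, so
\[
\log2\ge g(y^*+t\theta)-g(y^*)\ge\tfrac12\bigl(t/\sqrt n-N\bigr)-N .
\]
Thus $t\le2n^{5/2}$, which proves the first claim.

The densities $f_y$ have a common support, contained in $[0,\la_1]^{n-1}$. On this
support, $f_y/f_{y^*}$ lies between $\exp(\pm\la_1\|y-y^*\|_1)$. Since the
variance of a random variable $Y$ is $\min_a\E(Y-a)^2$, this
gives~\eqref{eq:stable}. The third derivatives of $g$ are third central moments
of $f_y$, which gives the last claim.
\end{proof}

\section{Lower bounding the volume of a polytope: Entropy of a controlled walk}
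\label{sec:lower}

We now turn to the setting of Section~\ref{sec:setup}. The goal of this section
is to show that a control which nearly satisfies the inequalities $|P_i|\le b_i$
certifies a lower bound on $\vol(K)$. The first step is a discrete-time form of a
well-known entropy bound; compare~\cite{Leh13}.

\begin{lemma}\label{lem:entropy}
For every control $u$, the endpoint $X_u$ has a density, and
$h(X_u)\ge\frac d2\log(2\pi)-J(u)$.
\end{lemma}

\begin{proof}
The map $\xi\mapsto\xi+u(\xi)$ shifts each block by a function of the earlier
blocks. It is therefore a bijection that preserves Lebesgue measure, and
$h(\xi+u)=h(\xi)$. Since $u_t$ is independent of $\xi_t$, we also have
$\E\|\xi+u\|^2=\E\|\xi\|^2+2J(u)$. So the relative entropy of $\xi+u$ with
respect to $\xi$ is $J(u)$.

Applying the same linear map to both vectors cannot increase relative entropy.
Hence the relative entropy of $X_u$ with respect to the centered Gaussian of
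covariance $\sigma^2I$, where $\sigma^2=(T+1)/T\ge1$, is at most $J(u)$. That is,
\[
-h(X_u)+\frac d2\log(2\pi\sigma^2)+\frac{\E\|X_u\|^2}{2\sigma^2}\le J(u).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:lower}
Let $u$ be a control and let $z$ be an interior point of $K$. If
$\cN(b_i,P_i)\le(1+7\delta)b_i$ for all $i$, then
\[
\log\vol(K)\ge\frac d2\log(2\pi)-J(u)-7\eps d.
\]
\end{proposition}

\begin{proof}
Write $X=X_u$. For $x\in\R^d$, define the non-negative integers
\[
k_i(x)=\Bigl\lfloor\frac1\eps\Bigl(-\frac{\ell_i(x)}{\ell_i(z)}-2\eps\Bigr)_+\Bigr\rfloor .
\]
By~\eqref{eq:Pb}, $k_i(X)\le(|P_i|-b_i)_+/(\eps\,\ell_i(z))$. Using
\eqref{eq:norm1} and then~\eqref{eq:param-facts}, we obtain
\begin{equation}\label{eq:Ek}
\E k_i(X)\le\frac{7\delta(A+2\eps)}\eps\le100\,\Lambda\,2^{-10\Lambda}e^{\Lambda}
\le e^{-2\Lambda}.
\end{equation}
A non-negative integer random variable of mean $a\le1$ has entropy at most that
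of the geometric law, namely $(1+a)\log(1+a)-a\log a\le3\sqrt a$. The vector
$k(X)=(k_i(X))_{i\le m}$ therefore satisfies
\begin{equation}\label{eq:Hk}
H(k(X))\le3me^{-\Lambda}\le3\eps d.
\end{equation}

For $a\in\R_{\ge0}^m$, consider the bounded polytope
\[
K(a)=\{x:\ell_i(x)\ge-(3+a_i)\,\eps\,\ell_i(z)\text{ for all }i\}.
\]
Every $x$ lies in $K(k(x))$. The uniform law maximizes entropy on a set of given
volume, so conditioning on $k(X)$ gives
\begin{equation}\label{eq:chain}
h(X)\le H(k(X))+\E\log\vol K(k(X)).
\end{equation}
The function $a\mapsto\log\vol K(a)$ is non-decreasing, and it is concave by the
Brunn-Minkowski inequality. Since $\E k_i(X)\le1$ by~\eqref{eq:Ek}, the last term
of~\eqref{eq:chain} is at most $\log\vol K(1,\dots,1)$. But
$K(1,\dots,1)=z+(1+4\eps)(K-z)$, so this is at most $\log\vol(K)+4\eps d$.
Together with~\eqref{eq:Hk}, this gives $h(X)\le\log\vol(K)+7\eps d$. The claim
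follows from Lemma~\ref{lem:entropy}.
\end{proof}

\section{Upper bounding the volume of a polytope: Controls of low degree}
\label{sec:upper}

We next show that the bound of Proposition~\ref{prop:lower} is nearly attained by
a control of low degree. Let $\bar z$ be the barycenter of $K$. Let $\kappa$ be
the relative entropy of the uniform measure on $K$ with respect to the standard
Gaussian measure. By~\eqref{eq:round}, $K$ contains a cube of side $2r/\sqrt d$,
and
\begin{equation}\label{eq:kappa}
\kappa\le\frac d2\log(2\pi)-\log\vol(K)+\frac{\eps^2}2\le\frac{2d^2}r .
\end{equation}
The width of $K$ in every direction is at least $2r$, so (F3) gives
\begin{equation}\label{eq:depth}
\ell_i(\bar z)\ge\frac rd\,\|\nabla\ell_i\|\ge\frac rd .
\end{equation}

The first step is to pass from continuous to discrete time. We do this by
applying the drift one step late.

\begin{lemma}\label{lem:discrete}
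There are a control $w$ and a uniformly distributed point $Z$ of $K$, defined on
the same probability space as $\xi$, such that $J(w)\le\kappa$ and
\[
X_w=\E[Z\mid\xi]+\xi_T/\sqrt T .
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:follmer} to the uniform measure on $K$, and let
$Z=B_1+\int_0^1v_s\,ds$. For $0\le t<T$, put
$\xi_t=\sqrt T(B_{(t+1)/T}-B_{t/T})$. Let $\xi_T$ be independent of everything
else. Define $w_0=0$ and
\[
w_{t+1}=\sqrt T\;\E\Bigl[\int_{t/T}^{(t+1)/T}v_s\,ds\Bigm|\xi\Bigr]
\qquad(0\le t<T).
\]
The blocks $\xi_{t+1},\dots,\xi_T$ are independent of the past at time $(t+1)/T$.
So $w_{t+1}$ depends only on $\xi_0,\dots,\xi_t$, and $w$ is a control. Jensen's
inequality gives $J(w)\le\frac12\E\int_0^1\|v_s\|^2ds=\kappa$. Summing over $t$
gives the formula for $X_w$.
\end{proof}

\begin{proposition}\label{prop:upper}
There is a control $u$ of low degree with $J(u)\le\kappa$ such that the pair
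$(u,\bar z)$ satisfies $\cN(b_i,P_i)\le(1+2\delta)b_i$ for all $i$.
\end{proposition}

\begin{proof}
Let $\rho=1/(1+\eps)$, and define an operator on $L^2$ by
\[
\cS f=f^{(0)}+\sum_{j=1}^D\rho^{\,j-1}f^{(j)}.
\]
It is a contraction, it fixes affine functions, and it introduces no dependence
on new variables. Take $w$ from Lemma~\ref{lem:discrete} and let $u_t=\cS w_t$,
coordinate by coordinate. Then $u$ is a control of low degree,
$J(u)\le J(w)\le\kappa$, and $X_u=\cS X_w$.

Fix $i$, and write $\ell_i(X_w)/\ell_i(\bar z)=f+\zeta$, where
\[
f=\E\Bigl[\frac{\ell_i(Z)}{\ell_i(\bar z)}\Bigm|\xi\Bigr],\qquad
\zeta=\frac{\nabla\ell_i\cdot\xi_T}{\ell_i(\bar z)\sqrt T}.
\]
By~\eqref{eq:depth} and the choice of $T$, we have $\|\zeta\|_2\le\delta$. The
random variable $\ell_i(Z)/\ell_i(\bar z)$ is non-negative and log-concave, with
mean $1$. So $f\ge0$ and $\E f=1$, and Jensen's inequality with (F2) gives
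\begin{equation}\label{eq:tails}
\|f\|_2^2\le2,\qquad\|(f-A)_+\|_2^2\le2e^{-A}\le2\delta^2.
\end{equation}

Let $f^{>D}=\sum_{j>D}f^{(j)}$. Since $\E f=1$, we have
$\cS f=(1+\eps)U_\rho(f-f^{>D})-\eps$. Therefore
$P_i/\ell_i(\bar z)=\cS f+\zeta-A=G_0+G_1$, where
\begin{align*}
G_0&=(1+\eps)\,U_\rho\min\{f,A\}-\eps-A,\\
G_1&=(1+\eps)\,U_\rho\bigl((f-A)_+\bigr)-(1+\eps)\,U_\rho f^{>D}+\zeta.
\end{align*}

The operator $U_\rho$ is an average, and $0\le\min\{f,A\}\le A$. Thus
$|G_0|\le A+\eps$ everywhere. Since
$\bigl(\frac{A+\eps}{A+2\eps}\bigr)^q\le e^{-q\eps/(2A)}=e^{-A/2}\le\delta$, it
follows that
\[
\cN(A+2\eps,G_0)\le(1+\delta)(A+2\eps).
\]

For $G_1$ we use~\eqref{eq:norm2}. It shows that
$\cN(0,U_\rho F)^2\le\sum_j\rho^j\|F^{(j)}\|_2^2$ for every $F\in L^2$, and that
$\cN(0,\zeta)\le\sqrt{1+\eps}\,\delta$. Also $\rho^{D/2}\le2^{-A}\le\delta$.
With~\eqref{eq:tails}, we get
\[
\cN(0,G_1)\le(1+\eps)\bigl(\sqrt2\,\delta+\sqrt2\,\rho^{D/2}+\delta\bigr)\le5\delta .
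\]
As $A\ge5$, subadditivity gives $\cN(A+2\eps,G_0+G_1)\le(1+2\delta)(A+2\eps)$.
Multiplying by $\ell_i(\bar z)$ completes the proof.
\end{proof}

\section{Main results and computational aspects}\label{sec:main}

We can now state the two theorems.

\begin{theorem}[\textbf{Kostka polytopes}]\label{thm:main}
There is an absolute constant $C_0$ such that every non-degenerate pair
$(\la,\mu)$ of real $n$-tuples satisfies
\[
(2\pi e)^{-(n-1)/2}\,\cE(\la,\mu)\le V_{\la,\mu}\le C_0^{\,n-1}\,\cE(\la,\mu).
\]
Moreover, there is a deterministic algorithm for the following task.

\noindent\textbf{INPUT:} A non-degenerate pair $\la,\mu\in\Q^n$ and a rational
$\eps\in(0,1/2)$.

\noindent\textbf{OUTPUT:} A rational number within $\eps$ of $\log\cE(\la,\mu)$.

\noindent\textbf{RUNTIME:} $\poly(\rep(\la,\mu,\eps))$ bit operations.
\end{theorem}

\begin{theorem}[\textbf{General polytopes}]\label{thm:general}
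There is a deterministic algorithm for the following task.

\noindent\textbf{INPUT:} A bounded polytope $K\subset\R^d$ with non-empty
interior, given by $m$ rational inequalities, and a rational $\eps\in(0,1/2)$.

\noindent\textbf{OUTPUT:} A rational number within $\eps d$ of $\log\vol(K)$.

\noindent\textbf{RUNTIME:}
$(m/\eps)^{O(\eps^{-6}\log^{10}(m/(\eps d)))}\cdot\poly(\rep(K,\eps))$ bit
operations.
\end{theorem}

The logarithms of these volumes are polynomially bounded in the input length, so
the outputs can also be exponentiated within the stated times.

\begin{corollary}\label{cor:horn}
The volume of a hive polytope of size $n$ with rational boundary values can be
deterministically approximated within $\exp(\eps n^2)$ in polynomial time, for
each fixed $\eps>0$. It can be approximated within $\exp(n^2/\log^an)$ in
quasi-polynomial time, for each fixed $a$. The same holds for the Horn density of
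a sum of two matrices with simple spectra.
\end{corollary}

\begin{proof}
A hive has $d=\binom{n-1}2$ free entries, subject to $3\binom n2\le9d$ rhombus
inequalities. Linear programming decides whether the volume is zero. If it is
not, Theorem~\ref{thm:general} applies. The Horn density is this volume times an
explicit ratio of Vandermonde determinants~\cite{KT01,CMZ20}.
\end{proof}

Both algorithms use the following special case of~\cite[Theorem~4.3.13]{GLS}.

\begin{theorem}[\textbf{Convex minimization}]\label{thm:GLS}
Let $F:\R^k\to\R$ be a convex function, given by an oracle that evaluates it at
rational points to any requested additive accuracy. Given rationals $R,\beta>0$,
one can find a rational $y$ with $F(y)\le\min_{\|x\|\le R}F(x)+\beta$, by a
deterministic algorithm that is oracle-polynomial in $k$ and $\rep(R,\beta)$.
\end{theorem}

\subsection{Computational aspects: Kostka polytopes}\label{sec:comp-kostka}

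The inequalities of Theorem~\ref{thm:main} were proved in
Proposition~\ref{prop:formula}, so only the algorithm remains. By~\eqref{eq:g},
adding the same constant to all entries of $\la$ and $\mu$ does not change $\cE$.
Multiplying both vectors by $t>0$ multiplies $\cE$ by $t^{N-(n-1)}$. We may
therefore assume that $\la$ and $\mu$ are integral and that $\la_n=0$. After this
reduction, $\log\la_1$ is polynomial in the input length.

\begin{lemma}\label{lem:scaling}
Let $x_1>\dots>x_n$, and define
\[
p_j=\sum_{l=j}^{n-1}x_l(\la_l-\la_{l+1}),\qquad
Q_{ij}=\exp\bigl(x_i(\la_j-\la_i)+p_i-p_j\bigr).
\]
Then $0<Q_{ij}\le1$ for all $i,j$, and
\[
\det Q=e^{-x\cdot\la}\det[\exp(x_i\la_j)]\ge\prod_{i<j}\bigl(1-e^{-(x_i-x_j)}\bigr).
\]
\end{lemma}

\begin{proof}
For $j\ge i$, the exponent in $Q_{ij}$ is
$\sum_{l=i}^{j-1}(x_l-x_i)(\la_l-\la_{l+1})\le0$. For $j<i$, it is
$\sum_{l=j}^{i-1}(x_i-x_l)(\la_l-\la_{l+1})\le0$. The identity for $\det Q$
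follows by taking out the row and column factors.

For the inequality we use Schur polynomials, as in~\cite[Section~5.1]{NS}. The
vector $\hat\la=\la-(n-1,\dots,1,0)$ is an integral partition. The bialternant
formula gives
\[
\det[\exp(x_i\la_j)]=s_{\hat\la}(e^{x_1},\dots,e^{x_n})\prod_{i<j}(e^{x_i}-e^{x_j}).
\]
The polynomial $s_{\hat\la}$ has non-negative coefficients, and the monomial with
exponent $\hat\la$ has coefficient $1$. So the first factor is at least
$e^{x\cdot\hat\la}$, which gives the claim.
\end{proof}

\begin{proposition}\label{prop:oracle}
Given rational $y$ and $\beta\in(0,1)$, one can compute $g(y)$ within $\beta$ in
time $\poly(\rep(\la,\mu,y,\beta))$.
\end{proposition}

\begin{proof}
It suffices to approximate $\log S_\la(y,0)$. Since $S_\la$ is symmetric, we may
sort $(y,0)$ in non-increasing order. Let $x$ be obtained by then adding
$(n-i)\eta$ to the $i$th entry, where $\eta=\beta/(2n^2\la_1)$. Each partial
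derivative of $\log S_\la$ lies in $[0,\la_1]$ by Proposition~\ref{prop:NS}, so
this changes the value by at most $\beta/2$. Lemma~\ref{lem:scaling} gives
\[
\log S_\la(x)=x\cdot\la+\log\det Q-\sum_{i<j}\log(x_i-x_j),
\qquad\det Q\ge(\eta/2)^N .
\]
Replace each entry of $Q$ by a rational number in $[0,1]$ within $2^{-k}$ of it.
This changes the determinant by at most $n\cdot n!\,2^{-k}$, so
$k=O(n^2\log(2/\eta))$ suffices for relative error $\beta/8$. An entry $e^{-t}$
is replaced by $0$ if $t\ge k$, and is otherwise computed from its Taylor series.
The rational determinant and the logarithms are then computed in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma_0=c_1n^{-5}$, where $c_1$ is a rational constant for which
Lemma~\ref{lem:hessian} holds, and let $\beta=\eps/(10n)$. If
$\|y-y^*\|_1=\beta/\la_1$, then Taylor's theorem and~\eqref{eq:stable} give
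\begin{equation}\label{eq:growth}
g(y)-g(y^*)\ge\frac{\sigma_0\beta^2}{6n\la_1^2}.
\end{equation}
By convexity, \eqref{eq:growth} also holds for all $y$ farther from $y^*$.

Lemma~\ref{lem:radial} gives $\|y^*\|\le n^3$. Apply Theorem~\ref{thm:GLS} with
$R=n^3$, with the oracle of Proposition~\ref{prop:oracle}, and with accuracy half
the right side of~\eqref{eq:growth}. In polynomial time we obtain $\hat y$ with
\[
0\le g(\hat y)-g(y^*)\le\beta\qquad\text{and}\qquad\|\hat y-y^*\|_1\le\beta/\la_1.
\]

The second difference
\[
t^{-2}\bigl(g(\hat y+te_i+te_j)-g(\hat y+te_i)-g(\hat y+te_j)+g(\hat y)\bigr)
\]
is within $2t\la_1^3$ of $\partial_i\partial_jg(\hat y)$, by
Lemma~\ref{lem:hessian}. Taking $t=\beta\sigma_0/(4n\la_1^3)$ and using the
oracle again, we get a symmetric rational matrix $\hat\Sigma$ whose entries are
within $\beta\sigma_0/n$ of those of $\nabla^2g(\hat y)$. Lemma~\ref{lem:hessian}
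now gives $(1-2\beta)\Sigma\preceq\hat\Sigma\preceq(1+3\beta)\Sigma$. Hence
\[
\tfrac12\log\bigl((n-1)!\bigr)+g(\hat y)-\tfrac12\log\det\hat\Sigma
\]
is within $\beta+2n\beta\le\eps/2$ of $\log\cE(\la,\mu)$. We output this number
to accuracy $\eps/2$.
\end{proof}

\subsection{Computational aspects: General polytopes}\label{sec:comp-general}

We return to the setting of Section~\ref{sec:setup}. For a polynomial $P$, the
function $U_\tau(b^q+P^q)$ is a polynomial that can be computed exactly. What
remains is to derandomize the outer expectation in $\cN$.

\begin{proposition}\label{prop:prg}
In time $M^{O(\Lambda^{10}/\eps^6)}$, one can list a finitely supported
probability distribution $\mathcal D$ on $\Q^M$, with rational weights, such that
\[
\tN(b,P):=\E_{x\sim\mathcal D}\bigl(U_\tau(b^q+P^q)(x)\bigr)^{1/q}
\]
lies between $(1-\delta)\cN(b,P)$ and $(1+\delta)\cN(b,P)$, for every real $b$
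and every polynomial $P$ of degree at most $D$.
\end{proposition}

\begin{proof}
Put $D'=qD$. For a positive even integer $k$, put $L=800\,kqD'/\eps$, and choose
the least such $k$ with $2^k\ge8L/\delta$. Then $k=O(\Lambda)$. Let
$\mathcal D_0$ be the distribution from Lemma~\ref{lem:moments} that matches the
Gaussian moments up to degree $kD'$. Let $\mathcal D$ be the law of
$(y_1+\dots+y_L)/\sqrt L$, where the $y_l$ are independent with law
$\mathcal D_0$. To make this rational, we first increase $L$ to the next perfect
square. It then satisfies
\[
800\,kqD'/\eps\le L\le\delta2^k/6.
\]
The time bound follows from $kD'L=O(\Lambda^{10}/\eps^6)$.

We start with Gaussian $y_1,\dots,y_L$ and change their laws to $\mathcal D_0$
one at a time. Condition on all but one of them, so that $x=x_0+y/\sqrt L$ with
$x_0$ fixed. Define
\[
s^2=\frac{\tau^2}L+1-\tau^2,\qquad\sigma=\frac\tau{s\sqrt L},\qquad
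F(y)=b^q+P(\tau x_0+sy)^q.
\]
Then $F$ is a non-negative polynomial of degree at most $D'$, and
\[
U_\tau(b^q+P^q)(x_0+y/\sqrt L)=U_\sigma F(y).
\]
By~\eqref{eq:param-facts}, $\sigma^2\le2q/(\eps L)$, so $\sigma\sqrt{kD'}\le1/20$.
We may assume $F\ne0$ and write $U_\sigma F=\|F\|_1(1+\Delta)$. Here
\[
\Delta=\frac1{\|F\|_1}\sum_{j\ge1}\sigma^jF^{(j)}
\]
is a polynomial of degree at most $D'$, and $\Delta\ge-1$ everywhere.

We claim that $\|\Delta\|_k\le1/2$. By~\eqref{eq:hyper1},
$\|F\|_4\le3^{D'/2}\|F\|_2$. Combining this with H\"older's inequality
$\|F\|_2\le\|F\|_1^{1/3}\|F\|_4^{2/3}$ gives $\|F\|_2\le3^{D'}\|F\|_1$. For
$p=1+1/D'$, a second use of H\"older's inequality gives
\[
\|F\|_p\le\|F\|_1\bigl(\|F\|_2/\|F\|_1\bigr)^{2/(D'+1)}\le9\|F\|_1 .
\]
So \eqref{eq:hyper1} and~\eqref{eq:hyper2} yield
$\|F^{(j)}\|_k\le9(kD')^{j/2}\|F\|_1$. Hence
$\|\Delta\|_k\le9\sum_{j\ge1}20^{-j}\le1/2$, as claimed.

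For all $t\ge-1$, we have
\[
\Bigl|(1+t)^{1/q}-\sum_{j<k}\binom{1/q}jt^j\Bigr|\le t^k .
\]
For $t\ge0$ this follows from the Lagrange form of the remainder. For
$-1\le t\le0$ it follows from $\sum_{j\ge1}\bigl|\binom{1/q}j\bigr|=1$. The
polynomials $\Delta^j$ with $j\le k$ have the same expectations under
$\mathcal D_0$ as under the Gaussian measure. The two expectations of
$(1+\Delta)^{1/q}$ therefore differ by at most $2\|\Delta\|_k^k\le2^{1-k}$. The
Gaussian one is at least $1-\|\Delta\|_1\ge1/2$.

Thus each replacement multiplies the conditional expectation of
$(U_\sigma F)^{1/q}$ by a factor within $2^{2-k}\le2\delta/(3L)$ of $1$. This
holds for every $x_0$, so it holds without the conditioning as well. After $L$
replacements, the total factor lies between $1-\delta$ and $1+\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
It suffices to treat the case where $1/\eps\ge10$ is an integer, and to achieve
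error $8\eps d$. Discard any constant inequalities. By~\cite[Theorem~4.6.1]{GLS},
one can find in polynomial time an ellipsoid that contains $K$, and that is
contained in $K$ after shrinking about its center by the factor $(d+1)\sqrt d$.
A rational affine change of variables with known determinant therefore
ensures~\eqref{eq:round}. We then rescale the inequalities so that
$\|\nabla\ell_i\|\ge1$.

Represent a control of low degree by its coefficients in the basis of products of
monic Hermite polynomials. There are $M^{O(D)}$ coefficients. The cost $J$ is a
rational diagonal quadratic form in them, and it is at least half the sum of
their squares. Put $W=2d^3/(\delta r^2)$, and define
\[
\Psi(u,z)=J(u)+W\sum_{i=1}^m\Bigl[\bigl(\tN(b_i,P_i)-(1+4\delta)b_i\bigr)_+
+\bigl(r/d-\ell_i(z)\bigr)_+\Bigr].
\]
The function $\tN$ is a seminorm and $(b_i,P_i)$ is affine in $(u,z)$, so $\Psi$
is convex. Since $K$ is bounded, $\Psi$ tends to infinity with $(u,z)$. Let
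$\Psi^*$ be its minimum. We claim that
\begin{equation}\label{eq:sandwich}
-\frac{\eps^2}2\le\Bigl(\frac d2\log(2\pi)-\Psi^*\Bigr)-\log\vol(K)\le7\eps d.
\end{equation}

For the pair $(u,\bar z)$ of Proposition~\ref{prop:upper},
Proposition~\ref{prop:prg} gives
$\tN(b_i,P_i)\le(1+\delta)(1+2\delta)b_i\le(1+4\delta)b_i$. Together
with~\eqref{eq:depth}, this shows that all the penalty terms vanish. Hence
$\Psi^*\le\kappa$, and~\eqref{eq:kappa} gives the left inequality
in~\eqref{eq:sandwich}.

Now let $(u,z)$ be a minimizer. Since $\Psi^*\le\kappa\le2d^2/r$, each of the
positive parts in the sum is at most $\delta r/d$. Thus $\ell_i(z)\ge r/(2d)$, so
$z$ is an interior point of $K$ and $b_i\ge r/d$. It follows that
$\tN(b_i,P_i)\le(1+5\delta)b_i$, and therefore
\[
\cN(b_i,P_i)\le\frac{1+5\delta}{1-\delta}\,b_i\le(1+7\delta)b_i .
\]
Proposition~\ref{prop:lower} and the inequality $J(u)\le\Psi^*$ give the right
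inequality in~\eqref{eq:sandwich}.

It remains to compute $\Psi^*$. A minimizer has $J(u)\le2d^2/r$ and $z\in K$, so
it lies in the ball of radius $5d^2/r$. At a rational point, the polynomials
$U_\tau(b_i^q+P_i^q)$ have rational coefficients and $M^{O(qD)}$ terms. We
evaluate them exactly on the support of $\mathcal D$ and approximate their $q$th
roots. This gives an evaluation oracle for $\Psi$ whose running time is
$M^{O(\Lambda^{10}/\eps^6)}$ times a polynomial in $\rep(K,\eps)$ and the length
of the query. By Theorem~\ref{thm:GLS}, we can compute
$\frac d2\log(2\pi)-\Psi^*$ within $\eps$. Since $M=(m/\eps)^{O(1)}$
by~\eqref{eq:params}, the running time is as stated.
\end{proof}

\appendix

\section{Moment-matching distributions}

For completeness we give the standard construction used in
Proposition~\ref{prop:prg}. The pruning step is that of Koller and
Megiddo~\cite{KM94}.

\begin{lemma}\label{lem:moments}
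Given integers $M,t\ge2$, one can list in time $M^{O(t)}$ a probability
distribution on $\Q^M$, with rational weights and at most $(M+1)^t$ atoms, whose
moments of degree at most $t$ are those of the standard Gaussian measure.
\end{lemma}

\begin{proof}
We first treat one coordinate. The Gauss-Hermite rule with $t+1$ nodes has the
required moments. Its nodes $x_j$ are the roots of the monic Hermite polynomial
$\mathrm{He}_{t+1}$, and its weights are $t!/((t+1)\mathrm{He}_t(x_j)^2)$. The
nodes have size $O(\sqrt t)$, so the weights are at least $2^{-\poly(t)}$. So are
the gaps between the nodes, by the root separation bound for integer polynomials.
Round the nodes to $\poly(t)$ bits, and solve the Vandermonde system for the
weights that reproduce the moments of degree $0,\dots,t$ exactly. With a large
enough polynomial, these rational weights are still positive.

Now add the coordinates one at a time. At each step, take the product of the
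current distribution with the one-dimensional one. Its weights are a non-negative
solution of a linear system with at most $(M+1)^t$ moment equations. Replace them
by a basic feasible solution, which has at most $(M+1)^t$ non-zero entries. The
coefficients of the system are monomials in the fixed nodes, and its right side
consists of Gaussian moments. The bit length of a basic solution is therefore
$M^{O(t)}$ at every step.
\end{proof}

\end{document}
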